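\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\ee}{\mathfrak e}
\newcommand{\rat}{\dashrightarrow}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{On the acylindrical hyperbolicity of mobile groups of birational transformations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

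\begin{document}
\maketitle

\begin{abstract}
We call a group of birational transformations mobile if it contains a dense subset of an algebraic family that moves every point freely. We prove a trichotomy for mobile groups on smooth rationally connected varieties of any dimension: such a group consists of automorphisms, or has an infinite normal subgroup preserving a fibration, or is acylindrically hyperbolic. The contracting elements are found directly in the metric defined by degrees.

As an application, every subgroup of $\Bir(\bbP^n(\bbC))$, $n\geq 2$, that contains a Zariski dense group of linear maps and one non-linear map is acylindrically hyperbolic. In particular, none of these groups is simple.
\end{abstract}

The plane Cremona group acts on the Picard--Manin hyperbolic space. Cantat--Lamy used this action to construct normal subgroups \cite{CL}, and it is now known to make the group acylindrically hyperbolic \cite{DGO,Lon}. One strength of this approach is that it passes to subgroups: any subgroup containing a suitable loxodromic element inherits the conclusion.

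In higher dimension the Hodge index theorem no longer provides such a space, and two other approaches have been followed. The first uses a complex adapted to one particular group. In this way Martin proved that $\mathrm{Tame}(\mathrm{SL}_2(\bbC))$ is acylindrically hyperbolic \cite{Mar}, and Lamy--Przytycki did the same for the tame automorphism group of $\bbC^3$ \cite{LP}. The second constructs homomorphisms by counting special links or divisors in a factorisation. This is how Blanc--Lamy--Zimmermann showed that $\Bir(\bbP^n)$ is not simple for $n\geq3$ \cite{BLZ}; see also Lin--Shinder \cite{LS}, and the free product decomposition of $\Bir(\bbP^3)$ due to Zikas \cite{Zik}. These homomorphisms are trivial on $\PGL_{n+1}$. They give no information on subgroups of its normal closure, such as the group generated by $\PGL_{n+1}$ and one of its conjugates.\\

In this article we show that hyperbolic behaviour is present in every dimension in the degrees themselves, and that it passes to a large class of subgroups. Throughout, $X$ is a smooth rationally connected complex projective variety of dimension $n\geq2$, and $H$ is a very ample divisor on $X$. We set $\deg D=D\cdot H^{n-1}$ for a class $D\in N^1(X)_{\mathbb R}$, and $\deg f=\deg f^*H$ for $f\in\Bir(X)$. We write $D\geq D'$ if $D-D'$ is pseudo-effective. Up to an additive constant, $\log\deg f+\log\deg f^{-1}$ is a length function on $\Bir(X)$, and we call the associated metric the \textit{degree metric}.

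A \textit{family} is an irreducible variety $T$ together with a birational map $(x,t)\mapsto(t(x),t)$ of $X\times T$ that is an isomorphism between two open sets meeting every fibre. We regard $t\in T$ as an element of $\Bir(X)$. The family is \textit{mobile} if the following holds for $T$ and for the inverse family $T^{-1}$:
\begin{quote}
for \emph{every} $x\in X$, the map is a local isomorphism at $(x,t)$ for general $t$, and the points $t(x)$ are dense in $X$.
\end{quote}
The basic examples on $\bbP^n$ are $\PGL_{n+1}$ and $\PGL_{n+1}\,f\,\PGL_{n+1}$, for an arbitrary $f$. The pull-back $t^*$ on $N^1(X)_{\mathbb R}$ is the same operator $\Phi_T$ for all general $t$. A mobile family is \textit{expanding} if $\Phi_TD\geq3(\deg D)H$ and $\Phi_{T^{-1}}D\geq3(\deg D)H$ for every pseudo-effective class $D$. Our criterion is the following.

\begin{thmA}
Let $T$ be an expanding family. For every large $N$ there is a dense open subset of $T^N$ on which the product $t_N\cdots t_1$ is a strongly contracting WPD element for the action of $\Bir(X)$ on the injective hull of the degree metric. Any subgroup of $\Bir(X)$ containing such a product is virtually cyclic or acylindrically hyperbolic.
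\end{thmA}

A subgroup $\Gamma$ of $\Bir(X)$ is \textit{mobile} if it contains a Zariski dense set of members of some mobile family. Such a group may well be finitely generated. A \textit{fibration} is a subfield $\bbC\subsetneq K\subsetneq\bbC(X)$ that is algebraically closed in $\bbC(X)$.

\begin{thmB}[trichotomy for mobile groups]
Let $\Gamma$ be a mobile subgroup of $\Bir(X)$. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $X$ is a flag variety and $\Gamma\subset\Aut(X)$;
\item an infinite normal subgroup of $\Gamma$ preserves a fibration;
\item $\Gamma$ is acylindrically hyperbolic.
\end{enumerate}
If $X$ has Picard number one, then (i) or (iii) holds.
\end{thmB}

Case (ii) is needed for products such as $\Bir(\bbP^2)\times\Bir(\bbP^2)$. For projective space we obtain a dichotomy.

\begin{thmC}
Let $n\geq2$, and let $\Gamma$ be a subgroup of $\Bir(\bbP^n(\bbC))$ containing a Zariski dense subgroup of $\PGL_{n+1}(\bbC)$. Then $\Gamma$ is contained in $\PGL_{n+1}(\bbC)$ or is acylindrically hyperbolic. In the second case it is SQ-universal and has non-abelian free normal subgroups.
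\end{thmC}

Thus adjoining \emph{any} non-linear map to the higher rank lattice $\mathrm{PSL}_{n+1}(\bbZ)$ gives an acylindrically hyperbolic group. The theorem covers the Cremona group itself, the normal closure of $\PGL_{n+1}$, and the group generated by $\PGL_{n+1}$ and the standard involution, studied in \cite{Des,BH}. Theorem B also applies to groups generated by point reflections of cubic hypersurfaces (Corollary \ref{cubic}).

Mobility is a real restriction. Our results say nothing about groups with only finitely many elements of each degree. Nor do they contain the theorems of \cite{Mar,LP}, where the same divisor at infinity is contracted again and again.\\

Let us outline the proof of Theorem A. The Jacobian formula underlying the Noether--Fano inequality limits how much a curve of bounded genus can pass through the centres of exceptional divisors. Along a general word, the base loci of all the letters have to share this one allowance. A bound for multiplicities at general points plays the same role for hypersurfaces. It follows that degrees grow exponentially away from a single place on the axis, and that they multiply across the axis. This is a numerical form of Martin's checkpoints. As in \cite[Theorem A]{Mar}, the WPD condition is then reduced to the finiteness of pointwise stabilisers, here of finite sets of valuations. The idea of tracking contracted hypersurfaces comes from Cantat--Cornulier and Lonjou--Urech \cite{CC,LU}. Composition with general linear maps was used by Cantat--D\'eserti--Xie to obstruct regularisation \cite{CDX}. That strong contraction survives in injective hulls was observed by Sisto--Zalloum \cite{SZ}.\\

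Section 1 contains a purely metric criterion. In Section 2 we verify it for general words and prove Theorem A. Expanding families are constructed in Section 3, where Theorems B and C are proved.

\section{A criterion for acylindrical hyperbolicity in non-geodesic spaces}

\subsection{Axes}

Let $G$ act by isometries on a geodesic space, and let $g\in G$ have quasi-isometrically embedded orbits. The element $g$ is \textit{strongly contracting} if, for some orbit, the balls disjoint from it have nearest-point projections to it of uniformly bounded diameter. It is \textit{WPD} if for every point $x$ and every $r$ there is $m$ such that only finitely many elements of $G$ move both $x$ and $g^mx$ by at most $r$. It suffices to check this for one $x$.

\begin{theorem}[{\cite[Theorem H]{BBF}, \cite[Theorem 1.2]{Osi}}]\label{BBF}
A group acting on a geodesic space with a strongly contracting WPD element is virtually cyclic or acylindrically hyperbolic.
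\end{theorem}

The degree metric is not geodesic, so we use a notion that involves only distances.

\begin{definition}
Let $(M,d)$ be a metric space and $R\geq1$ an integer. A sequence $(X_i)_{i\in\bbZ}$ in $M$ is an \textit{$R$-axis} if there is a map $\pi:M\to\bbZ$ such that:
\begin{itemize}
\item[(P0)] $d(X_i,X_{i+1})\leq R$ and $|\pi(X_i)-i|\leq R$ for all $i$;
\item[(P1)] if $|i-\pi(Y)|\geq R$, then moving $i$ one step away from $\pi(Y)$ increases $d(Y,X_i)$ by at least $1$;
\item[(P2)] if $\pi(Y)+R\leq i\leq\pi(Y')-R$, then $d(Y,Y')\geq d(Y,X_i)+d(X_i,Y')-R$.
\end{itemize}
\end{definition}

Property (P1) gives $d(Y,X_i)\geq|i-\pi(Y)|-R$, so an axis is quasi-isometrically embedded.

\begin{lem}\label{morse}
If $m\geq0$ and $d(X_0,Y)+d(Y,X_m)\leq d(X_0,X_m)+R$, then $d(Y,X_k)\leq7R^2$ for some $0\leq k\leq m$.
\end{lem}

\begin{proof}
We first claim that if $k$ lies between $j$ and $\pi(Y)$, then
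$$d(X_j,Y)\geq d(X_j,X_k)+d(X_k,Y)-6R^2.$$
If $|\pi(Y)-j|<3R$, this follows from (P0) and the triangle inequality. Otherwise (P2) applies to $X_j$ and $Y$ at an index within $2R$ of $k$, and the claim follows. It is trivial for $k=j$.

Now let $k$ be the point of $[0,m]$ nearest to $\pi(Y)$. Adding the inequalities for $j=0$ and $j=m$ gives $2d(Y,X_k)\leq R+12R^2$.
\end{proof}

\subsection{Passing to the injective hull}

The \textit{injective hull} $E(M)$ is the set of functions $\varphi:M\to\mathbb R$ satisfying
$$\varphi(Y)=\sup_{Y'\in M}\big(d(Y,Y')-\varphi(Y')\big),$$
with the supremum metric. It is geodesic, it contains $M$ isometrically with $d(\varphi,Y)=\varphi(Y)$, and isometries of $M$ extend to it canonically \cite{Lan}.

\begin{prop}\label{criterion}
Let $G$ act by isometries on $M$. Let $(X_i)$ be an $R$-axis, and let $g\in G$ and $N\geq1$ satisfy $gX_i=X_{i+N}$ for all $i$. Assume that only finitely many elements of $G$ move both $X_0$ and $X_N$ by at most $14R^2$. Then $g$ is a strongly contracting WPD element for the action on $E(M)$.
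\end{prop}

\begin{proof}
In this proof $C$ denotes constants depending only on $R$. Let $\varphi\in E(M)$, and let $m$ minimise $\varphi(X_m)$. Choose $Y\in M$ with $d(Y,X_{m+2})-\varphi(Y)\geq\varphi(X_{m+2})-1$. Then
$$d(Y,X_m)\leq\varphi(X_m)+\varphi(Y)\leq d(Y,X_{m+2})+1,$$
so $\pi(Y)<m+2+R$ by (P1). For $i\geq m+2+2R$, properties (P0) and (P1) now give
\begin{equation}\label{hull}
\varphi(X_i)\geq d(Y,X_i)-\varphi(Y)\geq\varphi(X_m)+(i-m)-C.
\end{equation}
With the symmetric statement, $\varphi(X_i)\geq\varphi(X_m)+|i-m|-C$ for all $i$.

Let $\psi\in E(M)$ have a nearest point $X_{m'}$ with $m'\geq m+4R+4$. Choose $Y'$ for $\psi$ in the symmetric way, so that $\pi(Y')>m'-2-R$. Apply (P2) and \eqref{hull} at $i=m+2+2R$. This yields
$$d(\varphi,\psi)\geq d(Y,Y')-\varphi(Y)-\psi(Y')\geq\varphi(X_m)+\psi(X_{m'})+|m'-m|-C.$$
The case $m'\leq m-4R-4$ is symmetric. The orbit $\langle g\rangle X_0$ is at distance at most $\varphi(X_m)+NR$ from $\varphi$. So if $\psi$ lies in a ball about $\varphi$ that misses the orbit, then $|m'-m|\leq NR+C$. Moreover, the points of the orbit nearest to $\psi$ have index within $NR+C$ of $m'$. Hence $g$ is strongly contracting.

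For the WPD condition, fix $r$. Choose a multiple $a\geq r+2R$ of $N$, and put $m=2a+N$. Suppose that $h$ moves $X_0$ and $X_m$ by at most $r$. Then $|\pi(hX_0)|\leq r+R$ and $|\pi(hX_m)-m|\leq r+R$, so (P2) applies to $hX_0$ and $hX_m$ at $i=a$ and at $i=a+N$. After translating by $h^{-1}$, Lemma \ref{morse} shows that $h^{-1}X_a$ and $h^{-1}X_{a+N}$ are within $7R^2$ of points $X_k$ and $X_{k'}$ with $0\leq k,k'\leq m$. If $h$ and $h'$ give the same pair $(k,k')$, then $h'h^{-1}$ moves both $X_a$ and $X_{a+N}$ by at most $14R^2$. By hypothesis this leaves finitely many possibilities for $h$.
\end{proof}

\section{A local criterion}

In this section $T$ is an expanding family and $\Phi=\Phi_T$. The letters $C$ and $\delta$ denote positive constants that may change from line to line. \emph{They depend only on $X$, $H$ and $T$, and never on $N$.}

\subsection{Charts, valuations and test curves}

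A \textit{model} is a smooth projective variety with a birational map from $X$. Classes on several models are intersected on a model dominating them all, and pull-backs are omitted from the notation. A \textit{chart} is a model whose underlying variety is $X$, that is, an element $y\in\Bir(X)$. The transition map from $y$ to $y'$ is $y'y^{-1}$, and $\Bir(X)$ acts on the set $M$ of charts by $k\cdot y=yk^{-1}$. Each chart $Y$ carries its own copy $H_Y$ of $H$, and we put
$$\deg(Y,Y')=H_{Y'}\cdot H_Y^{n-1},$$
which is the degree of the transition map. There is $C_0\geq2$ such that $\deg(f\circ f')\leq C_0\deg f\deg f'$ for all $f,f'$ \cite[Theorem 1]{Dan}. The degree metric is the invariant metric on $M$ given by
$$d(Y,Y')=\log\big(C_0\deg(Y,Y')\big)+\log\big(C_0\deg(Y',Y)\big)\qquad(Y\neq Y').$$

By a \textit{valuation} we mean the order of vanishing $v$ along a prime divisor $E_v$ of some model. We write $v\in Y$ if it is a prime divisor of $Y$. The log discrepancy $A_Y(v)$ equals $1$ if $v\in Y$, and is at least $2$ otherwise. A birational map $Y\rat Y'$ \textit{contracts} $v$ if $v\in Y$ and $v\notin Y'$. It \textit{exchanges} $v$ if it or its inverse contracts $v$.

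We use two standard facts. First, for an effective divisor $D$ on a chart $Y$ and a point $z$ of the centre of $v$,
\begin{equation}\label{skoda}
v(D)\leq A_Y(v)\,\mult_zD\leq A_Y(v)\deg D,
\end{equation}
because the log canonical threshold at $z$ is at least $1/\mult_zD$ \cite[9.5.13]{Laz}. Second, if a birational map $t$ contracts no component of an effective divisor $D$, then
\begin{equation}\label{backforth}
t^*(t^{-1})^*D-D\ \text{ is effective and supported on divisors contracted by }t.
\end{equation}

\begin{definition}
A \textit{test curve} is a curve $c$ on a model $W$, of one of two kinds:
\begin{itemize}
\item $W$ is a chart, and $c=c_W$ is the intersection of $n-1$ general hyperplane sections;
\item $c\simeq\bbP^1$ is a general fibre of a morphism from $W$ to a variety of dimension $n-1$.
\end{itemize}
\end{definition}

Such a curve avoids any given subset of codimension two, so it lifts to any model $Z$ above $W$ without meeting the exceptional locus. It is non-negative on pseudo-effective classes. The numbers $c(v)=E_v\cdot c\geq0$ do not depend on $Z$, and $K_Z\cdot c=K_W\cdot c\leq C$.

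\begin{lem}\label{budget}
For every test curve $c$ and every chart $Y$, we have $\sum_{v\notin Y}A_Y(v)\,c(v)\leq C\,H_Y\cdot c$.
\end{lem}

\begin{proof}
On a common resolution, $\sum_v(A_Y(v)-1)\,c(v)=K_Z\cdot c-K_Y\cdot c\leq C+C\,H_Y\cdot c$. It remains to note that $H_Y\cdot c\geq1$, and that $A_Y(v)\leq2(A_Y(v)-1)$ for $v\notin Y$.
\end{proof}

\subsection{General words}

Replacing $T$ by a dense open subset does not affect mobility. We may therefore assume that $T$ is smooth, and that $t^*=\Phi$ and $(t^{-1})^*=\Phi_{T^{-1}}$ for all $t\in T$. For $t:Y\rat Y'$ in $T$, let $\beta_t(v)$ be the order along $v$ of the base ideal of $t^*|H|$, so that
\begin{equation}\label{base}
H_{Y'}=(\Phi H)_Y-\sum_v\beta_t(v)E_v.
\end{equation}

\begin{lem}\label{ideal}
After shrinking $T$, there is an ideal sheaf $\ee$ on $X\times T$, not vanishing identically on any $\{x\}\times T$, such that each $t:Y\rat Y'$ in $T$ is a local isomorphism outside the zero set of $\ee_t$, and for all $v$
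$$\beta_t(v)\leq v(\ee_t),\qquad A_{Y'}(v)\leq A_Y(v)+v(\ee_t).$$
\end{lem}

\begin{proof}
Let $\Sigma\subset X\times T$ be the closed set where the family is not a local isomorphism. By mobility it contains no $\{x\}\times T$. Choose a resolution $p,q:\mathcal Z\to X\times T$ of the family with $p$ an isomorphism outside $\Sigma$. Shrink $T$ so that it restricts to a resolution of each member. The base scheme of the pull-back of $|H|$ is supported in $\Sigma$, and the relative canonical divisor $K_q$ of $q$ is supported in $p^{-1}(\Sigma)$. Let $\ee$ be a power of the ideal of $\Sigma$ that is contained in the base ideal and whose pull-back is contained in $\mathcal O(-K_q)$. The inequalities follow, since $A_{Y'}(v)-A_Y(v)=v(K_q)-v(K_p)$ on the fibre over $t$.
\end{proof}

In particular, the number and the degrees of the divisors contracted by $t\in T$ are bounded. We make the same arrangements for $T^{-1}$.

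A word $(t_1,\dots,t_N)\in T^N$ defines charts $X_i=t_i\cdots t_1$, with transition maps $t_i:X_{i-1}\rat X_i$. We write $H_i$ and $A_i$ for $H_{X_i}$ and $A_{X_i}$, we put $\beta_i=\beta_{t_i}$, and $\ee_i$ is the ideal $\ee_{t_i}$ on $X_{i-1}$.

\begin{prop}\label{general}
For every $N$, the words in a dense open subset of $T^N$ satisfy the following for all $0\leq s<u\leq N$.
\begin{itemize}
\item[(G1)] For every valuation $v$, we have $\sum_{s<i\leq u}v(\ee_i)\leq CA_s(v)$. Hence $A_u(v)\leq CA_s(v)$.
\item[(G2)] If $t_i$ exchanges $v$ and $i<l\leq N$, then $t_l$ is a local isomorphism at the generic point of the centre of $v$ on $X_{l-1}$.
\item[(G3)] For every effective divisor $D$ on $X_u$,
$$\sum_{s<i\leq u}\ \sum_{v\text{ contracted by }t_i}v(D)\leq C(u-s)^{1-1/n}\deg D.$$
\end{itemize}
\end{prop}

\begin{proof}
(G1) The order of $\ee|_{\{x\}\times T}$ at $t$ is finite and upper semicontinuous in $(x,t)$, hence bounded. So there is $\varepsilon>0$ such that $(T,\varepsilon\,\ee|_{\{x\}\times T})$ is log canonical for every $x\in X$. We show by induction on $u$ that $\varepsilon\sum_{s<i\leq u}v(\ee_i)\leq A_s(v)$ for all $v$.

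Fix $t_{s+1},\dots,t_{u-1}$ for which the corresponding inequality holds. Take a model $Z$ dominating $X_s,\dots,X_{u-1}$, on which each $\ee_i$ with $s<i<u$ becomes the ideal of a divisor $F_i$, and on which
$$B=\varepsilon\sum_{s<i<u}F_i-K_{Z/X_s}$$
has simple normal crossing support. By induction, the coefficients of $B$ are at most $1$. Near a point $z\in Z$ we can thus choose coordinates with $B\leq\sum_{k=1}^n\{z_k=0\}$. Pull $\ee$ back to $Z\times T$ through $Z\to X_{u-1}$, and apply inversion of adjunction \cite{Kaw} to the $n$ hypersurfaces $\{z_k=0\}$ in turn. Since the restriction to $\{z\}\times T$ is log canonical, the pair $(Z\times T,\,B\times T+\varepsilon\ee)$ has non-negative log discrepancies near $\{z\}\times T$. This holds for every $z$. By generic smoothness, the same is true of $(Z,B+\varepsilon\ee_{t_u})$ for general $t_u$, which is the required inequality.

The inequality therefore holds for a dense set of words. It can be read off a log resolution taken in family, so it holds on a dense open set. The bound on $A_u$ follows from Lemma \ref{ideal}.

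(G2) After passing to a generically finite cover of $T$, we can label the valuations exchanged by $t$ as $v^1(t),\dots,v^r(t)$. We can also choose, algebraically in $t$, a point $z^\alpha(t)$ on the centre of $v^\alpha(t)$ in the target of $t$. By mobility, for a general word each $t_l$ with $l>i$ is a local isomorphism at the image of $z^\alpha(t_i)$. This gives (G2). Dense open conditions on the cover give dense open conditions on $T^N$.

(G3) We first recall that for $\ell$ general points $z_1,\dots,z_\ell$ of $X$ and every effective divisor $D$,
\begin{equation}\label{seshadri}
\sum_j\mult_{z_j}D\leq3^{n-1}\ell^{1-1/n}\deg D.
\end{equation}
Indeed, put $k=\lceil\ell^{1/n}\rceil$ and blow up the $k^nH^n\geq\ell$ intersection points of $n$ general members of $|kH|$. With $E$ the total exceptional divisor, $kH-E$ is base point free and $(k+1)H-E$ is ample. Ampleness persists when the points are moved to general position. Intersecting $((k+1)H-E)^{n-1}$ with the strict transform of $D$ gives \eqref{seshadri}.

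Fix $\alpha$, and let $i$ range over the integers of a given parity with $s<i<u$. We claim that the images of the points $z^\alpha(t_i)$ in $X_u$ form a general tuple. Suppose by induction that the earlier points form a general tuple in $X_{i-1}$. This tuple does not depend on $t_i$ or $t_{i+1}$, so its image in $X_{i+1}$ is general for any fixed $t_i$ and $t_{i+1}$. The new point $t_{i+1}(z^\alpha(t_i))$ is general as $t_{i+1}$ varies, by mobility. The remaining letters preserve generality, which proves the claim.

If $t_i$ contracts $v$, then $A_{i-1}(v)=1$, so $A_u(v)\leq C$ by (G1). Now apply \eqref{skoda} and \eqref{seshadri} for each label and each parity. The terms with $i=u$ contribute at most $C\deg D$, by \eqref{skoda}.
\end{proof}

From now on we choose $(t_1,\dots,t_N)$ so that all its cyclic permutations satisfy Proposition \ref{general}, and so that their inverse words satisfy it for $T^{-1}$. This is a dense open condition. Extend the word by $t_{i+N}=t_i$, which defines charts $X_i$ for all $i\in\bbZ$. Properties (G1)--(G3) hold on every interval of length at most $N$, in both directions. So every statement below has a \textit{mirror} statement, obtained by reversing the order of the indices. The element $g=(t_N\cdots t_1)^{-1}$ satisfies $g\cdot X_i=X_{i+N}$.

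\subsection{Degrees along a general word}

To a test curve $c$ and to a chart $Y$ we attach the sequences of positive integers
$$a_i=H_i\cdot c,\qquad b_i=\deg(X_i,Y).$$
Let $\theta$ be a general hyperplane section of $Y$, and $\theta_i$ its strict transform on $X_i$. Then $b_i=\deg\theta_i$, and
\begin{equation}\label{theta}
\theta_{i-1}\equiv\Phi\theta_i-\sum_{v\text{ contracted by }t_i}v(\theta_i)E_v .
\end{equation}
By \eqref{base}, \eqref{theta} and their mirrors, the ratios of consecutive terms of either sequence are bounded by $C$.

\begin{prop}\label{steep}
There is a constant $L$ such that the following holds when $N\geq2L$. Let $(x_i)$ be one of the sequences $(a_i)$ or $(b_i)$, and let $m$ be an index where it is minimal. Then $x_{i+1}\geq2x_i$ for $i\geq m+L$, and $x_{i-1}\geq2x_i$ for $i\leq m-L$.
\end{prop}

\begin{proof}
Let $s<u\leq s+N$. By \eqref{base} and $\Phi H\geq3H$, we have $3a_{i-1}-a_i\leq\sum_v\beta_i(v)c(v)$. If $v\in X_s$ and $s<i\leq u$, then $\beta_i(v)=0$: either $v\in X_{i-1}$, and the base locus has codimension at least two, or $v$ was contracted earlier and (G2) applies. So (G1) and Lemma \ref{budget} give
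$$\sum_{s<i\leq u}(3a_{i-1}-a_i)_+\leq C\sum_{v\notin X_s}A_s(v)c(v)\leq Ca_s.$$
If $t_i$ contracts $v$, then $v(\theta_i)=v(\theta_u)$ by (G2). So \eqref{theta}, the expansion property and (G3) give
$$\sum_{s<i\leq u}(3b_i-b_{i-1})_+\leq C(u-s)^{1-1/n}b_u.$$
Choose $L$ with $C(2L)^{1-1/n}\leq L$ and $C\leq L$. Taking mirrors into account, both sequences then satisfy
\begin{equation}\label{flare}
\sum_{s<i\leq u}(3x_{i-1}-x_i)_+\leq Lx_s\qquad\text{for }s<u\leq s+2L,
\end{equation}
together with the mirror inequality.

Take $s=m$ and $u=m+L$. Dropping the positive parts, we get
$$x_{m+L}\geq3x_m+2\sum_{m<i<m+L}x_i-Lx_m\geq Lx_m.$$
We now argue by induction on $i\geq m+L$. Put $s=m$ if $i<m+2L$, and $s=i-L$ otherwise. In both cases $x_i\geq Lx_s$, so \eqref{flare} gives $x_{i+1}\geq3x_i-Lx_s\geq2x_i$. The other half is the mirror statement.
\end{proof}

Choose indices $m(c)$ and $m(Y)$ at which $(a_i)$ and $(b_i)$ are minimal. The next proposition is the heart of the argument.

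\begin{prop}\label{checkpoint}
There are constants $L_1$ and $\delta$ such that the following holds when $N\geq2L_1$.
\begin{enumerate}[(a)]
\item If $i$ lies between $m(c)$ and $m(Y)$, at distance at least $L_1$ from both, then $H_Y\cdot c\geq\delta\,a_ib_i$.
\item For all but at most $2L_1+1$ values of $i$, we have $\sum_{v\text{ exchanged by }t_i}c(v)\geq\delta a_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L_1=L+\ell$, where $\ell$ is a large constant chosen below.

(a) By mirror symmetry we may assume $m(c)<i<m(Y)$. Put $s=i-\ell$ and $u=i+\ell$, so that $a_s\leq2^{-\ell}a_i$ and $b_u\leq2^{-\ell}b_i$. On a common resolution,
$$H_Y\cdot c=\theta_i\cdot c-\sum_{v\notin X_i}v(\theta_i)\,c(v).$$
We split the sum in two. If $v\notin X_s$, then $v(\theta_i)\leq A_i(v)b_i\leq CA_s(v)b_i$ by \eqref{skoda} and (G1). By Lemma \ref{budget}, these valuations contribute at most $Ca_sb_i$. If $v\in X_s$, then $v$ is contracted between $s$ and $i$. By (G2), the map $X_i\rat X_u$ is a local isomorphism at its centre, so
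$$v(\theta_i)=v(\theta_u)\leq A_u(v)b_u=A_i(v)b_u.$$
These valuations contribute at most $Ca_ib_u$.

For the main term we use \eqref{theta} at the index $i+1$. The divisors contracted by $t_{i+1}$ are bounded in number and degree, and each has coefficient $v(\theta_{i+1})=v(\theta_u)\leq Cb_u$. Since $\Phi\theta_{i+1}\geq3b_{i+1}H$ and $b_{i+1}\geq b_i/C$, we get $\theta_i\cdot c\geq a_ib_i/C-Ca_ib_u$. Altogether
$$H_Y\cdot c\geq\big(1/C-C2^{-\ell}\big)a_ib_i,$$
which proves (a) for large $\ell$.

(b) By mirror symmetry it suffices to treat $i\geq m(c)+L_1$. Put $s=i-\ell$, so that $a_s\leq2^{1-\ell}a_{i-1}$. Apply \eqref{backforth} to $t_i$ and a general hyperplane section of $X_{i-1}$. This gives an effective divisor $J$ on $X_{i-1}$, supported on the divisors contracted by $t_i$, whose class is $\Phi_T\Phi_{T^{-1}}H-H\geq8H$. Its degree is bounded, so its coefficients are bounded and $v(J)\leq Cv(\ee_i)$ for all $v$. We have
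$$8a_{i-1}\leq J\cdot c=\sum_vv(J)\,c(v).$$
The valuations $v\notin X_s$ contribute at most $Ca_s$, by (G1) and Lemma \ref{budget}. If $v\in X_s$ and $v\notin X_{i-1}$, then $v(J)=0$ by (G2). The remaining non-zero terms come from components of $J$. For large $\ell$ we conclude that $a_{i-1}\leq C\sum c(v)$, the sum being over the valuations contracted by $t_i$.
\end{proof}

\begin{cor}\label{axis}
There is an integer $R$, independent of $N$, such that $(X_i)$ is an $R$-axis in $M$ for all large $N$.
\end{cor}

\begin{proof}
Set $\pi(Y)=m(c_Y)$. For the test curve $c_Y$ and the chart $Y$, we have $a_i=\deg(Y,X_i)$, $b_i=\deg(X_i,Y)$ and $H_Y\cdot c_Y=H^n$. If $m(c_Y)$ and $m(Y)$ were far apart, then Propositions \ref{steep} and \ref{checkpoint}(a) would make $H_Y\cdot c_Y$ large. Hence $|\pi(Y)-m(Y)|\leq C$.

For $Y=X_j$ we have $a_j=H^n$, so $|\pi(X_j)-j|\leq C$ by Proposition \ref{steep}. As the members of $T$ and $T^{-1}$ have bounded degree, (P0) follows. Property (P1) follows from Proposition \ref{steep}, since $2\log2>1$. Finally, let $\pi(Y)+R\leq i\leq\pi(Y')-R$ with $R$ large. Proposition \ref{checkpoint}(a), applied to $(c_Y,Y')$ and to $(c_{Y'},Y)$, gives
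$$\deg(Y,Y')\geq\delta\deg(Y,X_i)\deg(X_i,Y'),\qquad\deg(Y',Y)\geq\delta\deg(Y',X_i)\deg(X_i,Y).$$
Taking logarithms yields (P2).
\end{proof}

\subsection{Stabilisers}

Let $S$ be the finite set of valuations exchanged by $X_0\rat X_N$. By (G2), no valuation is exchanged by two of the maps $t_1,\dots,t_N$. So $S$ is the disjoint union of the sets of valuations exchanged by these maps.

We use Weil's regularisation theorem in the following form \cite{Wei}, \cite[\S2]{Can}: a subgroup of $\Bir(X)$ of bounded degree acts regularly on some model $W$, as a subgroup of an algebraic subgroup of $\Aut(W)$ with finitely many components.

\begin{lem}\label{stab}
Let $S'\subset S$ with $|S\setminus S'|\leq q$, and assume $N\geq q+2L_1+4$. Then the pointwise stabiliser $F$ of $S'$ in $\Bir(X)$ is finite.
\end{lem}

\begin{proof}
Let $c$ be a test curve. There are at least three indices $1\leq i\leq N$ for which Proposition \ref{checkpoint}(b) holds and all valuations exchanged by $t_i$ lie in $S'$. Hence
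\begin{equation}\label{meets}
c(v)>0\ \text{ for at least three }v\in S',\qquad H_0\cdot c\leq C^N\sum_{v\in S'}c(v).
\end{equation}
For $k\in F$, the test curve of the chart $k\cdot X_0$ has the same numbers $c(v)$, $v\in S'$, as that of $X_0$. The second part of \eqref{meets} therefore bounds $\deg k=\deg(k\cdot X_0,X_0)$.

Regularise $F$ on a model $W$, and let $\overline F$ be its Zariski closure. The centre of each $v\in S'$ is invariant under $F$, hence under $\overline F$. By blowing up centres repeatedly \cite[Lemma 2.45]{KM} and resolving equivariantly, we may assume that each $v\in S'$ is an $\overline F$-invariant prime divisor of $W$.

Suppose that $F$ is infinite. Since $W$ is rationally connected, the identity component of $\overline F$ is linear, so it contains a copy of $\mathbb G_a$ or $\mathbb G_m$. After a further equivariant modification, the rational quotient by this subgroup is a morphism. Its general fibre is a test curve $c\simeq\bbP^1$, made of one open orbit and at most two other points. The open orbit misses the divisors of $S'$, and $c$ misses their pairwise intersections. So $c$ meets at most two of them, contradicting \eqref{meets}.
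\end{proof}

\begin{proof}[Proof of Theorem A]
A map $f\in\Bir(X)$ contracts at most $C\deg f$ divisors. Indeed, they all occur in the Jacobian divisor, which is effective of class $K_X-f^*K_X$. Hence there is $q$, independent of $N$, such that a transition map between charts at distance at most $14R^2$ exchanges at most $q/2$ valuations. Take $N\geq q+2L_1+4$, large enough for Corollary \ref{axis}.

Let $k$ move both $X_0$ and $X_N$ by at most $14R^2$. Then $S'=S\cap kS$ satisfies $|S\setminus S'|\leq q$, and $k^{-1}$ restricts to a map $S'\to S$. There are finitely many such partial maps. If $k$ and $k'$ give the same one, then $k'k^{-1}$ fixes $S'$ pointwise. By Lemma \ref{stab}, there are only finitely many such $k$. Proposition \ref{criterion} now applies to $g$, hence also to $g^{-1}=t_N\cdots t_1$. The last assertion is Theorem \ref{BBF}.
\end{proof}

\section{Application: mobile groups}

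\subsection{Existence of expanding families}

Let $\Gamma$ be a mobile group. A \textit{$\Gamma$-family} is a mobile family in which the members of $\Gamma$ are Zariski dense. If $T$ and $T'$ are $\Gamma$-families and $\gamma\in\Gamma$, then $T^{-1}$ and the family $T\gamma T'$ of products $t\gamma t'$ are $\Gamma$-families. This holds because $t'(x)$ is a general point for every $x$.

Let $\Gamma^\circ$ be the subgroup generated by the elements $w'^{-1}w$, where $w,w'\in\Gamma$ are members of a common $\Gamma$-family $W$. It is infinite. It is also normal: every element of $\Gamma$ can be written $\gamma t$ with $t\in T\cap\Gamma$, and conjugation by it gives $(w'\gamma t)^{-1}(w\gamma t)$, which comes from the family $W\gamma T$.

Preserving a fibration with transcendence basis $\varphi_1,\dots,\varphi_r$ is a closed condition on the members $k$ of a family, as it is expressed by the identities $d(\varphi_j\circ k)\wedge d\varphi_1\wedge\dots\wedge d\varphi_r=0$. So to show that $\Gamma^\circ$ preserves a fibration, it suffices to consider $w'^{-1}w$ for general $w,w'\in W$.

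\begin{lem}\label{operators}
Let $T$, $T'$ and $W$ be mobile families, and put $\Psi_W=\Phi_W\Phi_{W^{-1}}$.
\begin{enumerate}[(a)]
\item $\Phi_{TT'}=\Phi_{T'}\Phi_T$. In particular, $\Psi_W$ is the operator of $W^{-1}W$.
\item $\Phi_T$ sends pseudo-effective classes to nef classes.
\item If $D$ is pseudo-effective, then $\Psi_WD-D$ is a non-negative combination of prime divisors.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), a general $t$ is regular at the centres of the divisors contracted by a given $t'$, so $(tt')^*=t'^*t^*$. For (b), given an effective divisor $D$ and a point $x$ on a curve, the support of $t^*D$ misses $x$ for general $t$. For (c), choose an effective divisor in each of the countably many effective integral classes. A very general $w\in W$ contracts no component of any of them. By \eqref{backforth} and continuity, $\Psi_W-\mathrm{id}$ maps the pseudo-effective cone into the closed cone spanned by the finitely many divisors contracted by $w$.
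\end{proof}

\begin{prop}\label{expanding}
Assume that some element $f\in\Gamma$ contracts a divisor. Assume also that $X$ has Picard number one, or that $\Gamma^\circ$ preserves no fibration. Then there is an expanding $\Gamma$-family.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the semigroup generated by the operators $\Psi_W$ of all $\Gamma$-families. Each $\Psi\in\mathcal S$ is the operator of a $\Gamma$-family, preserves the pseudo-effective cone, and satisfies $\Psi D\geq D$ on it.

\smallskip
\emph{Step 1: if $D\neq0$ is pseudo-effective, then $\Psi_WD\neq D$ for some $W$.}
Suppose not. For each $W$, the classes $D'=\Phi_{W^{-1}}D$ and $D=\Phi_WD'$ are nef. Let $p,q:Z\to X$ resolve a general $w=qp^{-1}$ in $W$. The negativity lemma \cite[Lemma 3.39]{KM} gives $p^*D\geq q^*D'$ and $q^*D'\geq p^*D$, so $p^*D\equiv q^*D'$. This has two consequences. The class $D$ vanishes on the curves contracted by $w$. And for general $w,w'$, the map $w'^{-1}w$ preserves the $D$-degree of the general member of any covering family of curves.

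A divisor contracted by $f$ is covered by rational curves contracted by $f$; let $e$ be a general one. For a $\Gamma$-family $T$, a general member $tft'$ of $TfT$ contracts $t'^{-1}(e)$. These curves form a covering family of $D$-trivial rational curves. If the Picard number is one, this is already a contradiction.

Otherwise, let $K$ be the field of functions that are constant on the general member of every covering family of $D$-trivial rational curves. It is algebraically closed in $\bbC(X)$, it is $\Gamma^\circ$-invariant, and it is not $\bbC(X)$. Hence $K=\bbC$. The fibres of the rational quotient by finitely many such families are the classes of points joined by chains of their members \cite[IV.4.16]{Kol}. So, for suitable families, any two points of $X$ are joined by a chain of members and of their limits. In this situation the components of these curves span $N_1(X)$ \cite[IV.3.13.3]{Kol}. The nef class $D$ vanishes on all of them, so $D=0$, a contradiction.

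\smallskip
\emph{Step 2: if $E$ is a non-zero effective divisor, then $\Psi E$ is big for some $\Psi\in\mathcal S$.}
This is clear for Picard number one. In general, linear and numerical equivalence agree on $X$, as it is rationally connected. For an effective class $D$, let $K(D)$ be the algebraic closure in $\bbC(X)$ of the field generated by ratios of sections of multiples of $D$. Choose $\Psi$ so that $K=K(\Psi E)$ has maximal transcendence degree. By Lemma \ref{operators}(c) and maximality, $K(\Psi_W\Psi E)=K$ for all $W$. For general $w,w'\in W$, the map $w'^{-1}w$ pulls a ratio of sections of $m\Psi E$ back to a ratio of sections of $m\Psi_W\Psi E$. So $K$ is $\Gamma^\circ$-invariant.

The non-zero divisors $w^*(w'^{-1})^*E$ all have class $\Psi_WE$, and by mobility they have no common point. Therefore $K\neq\bbC$. It follows that $K=\bbC(X)$, that is, $\Psi E$ is big.

\smallskip
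\emph{Step 3.} Let $D\neq0$ be pseudo-effective. By Step 1 and Lemma \ref{operators}(c), there is $W$ with $\Psi_WD-D\geq\varepsilon E$, for some prime divisor $E$ and some $\varepsilon>0$. With $\Psi$ as in Step 2, the class $\Psi\Psi_WD-D\geq\varepsilon\Psi E$ is big. Bigness is an open condition, and the pseudo-effective classes of degree one form a compact set. So finitely many elements of $\mathcal S$ suffice for all $D$.

Let $\Psi_0$ be a palindromic word in the generators $\Psi_W$ that contains each of these elements as a subword of consecutive letters. Since every generator dominates the identity, $\Psi_0D-D$ is big for all pseudo-effective $D\neq0$. By compactness, $\Psi_0D\geq D+\delta(\deg D)H$ for some $\delta>0$. Hence $\Psi_0^{k+1}D\geq\delta(1+\delta)^k(\deg D)H$ for all $k$. The word being palindromic, the $\Gamma$-family corresponding to $\Psi_0^{k+1}$ has the same operator as its inverse. It is expanding for large $k$.
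\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose first that no element of $\Gamma$ contracts a divisor, and let $T$ be a $\Gamma$-family. By density, a general member of $T$ is an isomorphism in codimension one, so $\Psi_T=\mathrm{id}$. For general $t,t'\in T$, the map $t'^{-1}t$ is then an isomorphism in codimension one fixing the class of $H$, hence an automorphism. These automorphisms form an irreducible family containing the identity, and they give every point a dense orbit. So $X$ is homogeneous. Being rationally connected, it is a flag variety. The elements of $\Gamma$ preserve the ample class $-K_X$, so they are automorphisms, and (i) holds.

Suppose now that some element contracts a divisor. If the Picard number is greater than one and $\Gamma^\circ$ preserves a fibration, then (ii) holds. Otherwise Proposition \ref{expanding} provides an expanding $\Gamma$-family $T$. The words with letters in $\Gamma$ are dense in $T^N$, so $\Gamma$ contains an element $g$ as in Theorem A. The degrees of the powers of $g$ tend to infinity, whereas $\Gamma\cap T$ gives infinitely many elements of bounded degree. Thus $\langle g\rangle$ has infinite index in $\Gamma$. So $\Gamma$ is not virtually cyclic, and (iii) holds.
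\end{proof}

\subsection{Cremona groups and cubic hypersurfaces}

\begin{proof}[Proof of Theorem C]
The family $\PGL_{n+1}(\bbC)$ is mobile, and $\Gamma$ meets it in a dense subset. Since $\bbP^n$ has Picard number one, Theorem B gives the dichotomy. Acylindrically hyperbolic groups are SQ-universal and have non-abelian free normal subgroups \cite[\S8]{DGO}, \cite{Osi}.
\end{proof}

The contracting elements are explicit here. If $f$ is not linear, then the product of two copies of $\PGL_{n+1}\,f\,\PGL_{n+1}$ is expanding. So for every large even $N$, the map $A_1fA_2f\cdots A_Nf$ is strongly contracting and WPD in the whole Cremona group, for all $(A_1,\dots,A_N)$ in a dense open subset of $\PGL_{n+1}^N$.

Our last example needs no automorphisms at all. For a point $p$ of a smooth cubic hypersurface $X$, let $\sigma_p$ be the birational involution that swaps the two further points of $X$ on a line through $p$.

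\begin{cor}\label{cubic}
Let $X\subset\bbP^{n+1}$ be a smooth cubic hypersurface with $n\geq3$, and let $P\subset X$ be Zariski dense. Every subgroup of $\Bir(X)$ containing the involutions $\sigma_p$, $p\in P$, is acylindrically hyperbolic.
\end{cor}

\begin{proof}
Fix $x\in X$. For general $p$, the line through $x$ and $p$ meets $X$ in three distinct points, so the family $(\sigma_p)_{p\in X}$ is a local isomorphism at $(x,p)$. The points $\sigma_p(x)=\sigma_x(p)$ are dense in $X$. The family is its own inverse, hence mobile. The variety $X$ is Fano of Picard number one, and $\sigma_p$ is not an automorphism for general $p$, since it contracts the tangent hyperplane section at $p$. Theorem B applies.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).
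\bibitem{BH} J. Blanc, I. Hed\'en, The group of Cremona transformations generated by linear maps and the standard involution, \emph{Ann. Inst. Fourier} 65 (2015).
\bibitem{BLZ} J. Blanc, S. Lamy, S. Zimmermann, Quotients of higher-dimensional Cremona groups, \emph{Acta Math.} 226 (2021).
\bibitem{Can} S. Cantat, Morphisms between Cremona groups, and characterization of rational varieties, \emph{Compos. Math.} 150 (2014).
\bibitem{CC} S. Cantat, Y. de Cornulier, Commensurating actions of birational groups and groups of pseudo-automorphisms, \emph{J. \'Ec. polytech. Math.} 6 (2019).
\bibitem{CDX} S. Cantat, J. D\'eserti, J. Xie, Three chapters on Cremona groups, \emph{Indiana Univ. Math. J.} 70 (2021).
\bibitem{CL} S. Cantat, S. Lamy, Normal subgroups in the Cremona group, \emph{Acta Math.} 210 (2013).
\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017).
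\bibitem{Dan} N.-B. Dang, Degrees of iterates of rational maps on normal projective varieties, \emph{Proc. Lond. Math. Soc.} 121 (2020).
\bibitem{Des} J. D\'eserti, Some properties of the group of birational maps generated by the automorphisms of $\bbP^n_\bbC$ and the standard involution, \emph{Math. Z.} 281 (2015).
\bibitem{Kaw} M. Kawakita, Inversion of adjunction on log canonicity, \emph{Invent. Math.} 167 (2007).
\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{LP} S. Lamy, P. Przytycki, Acylindrical hyperbolicity of the three-dimensional tame automorphism group, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem{Lan} U. Lang, Injective hulls of certain discrete metric spaces and groups, \emph{J. Topol. Anal.} 5 (2013).
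\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{LS} H.-Y. Lin, E. Shinder, Motivic invariants of birational maps, \emph{Ann. of Math.} 199 (2024).
\bibitem{Lon} A. Lonjou, Non simplicit\'e du groupe de Cremona sur tout corps, \emph{Ann. Inst. Fourier} 66 (2016).
\bibitem{LU} A. Lonjou, C. Urech, Actions of Cremona groups on CAT(0) cube complexes, \emph{Duke Math. J.} 170 (2021).
\bibitem{Mar} A. Martin, On the acylindrical hyperbolicity of the tame automorphism group of $\mathrm{SL}_2(\bbC)$, \emph{Bull. Lond. Math. Soc.} 49 (2017).
\bibitem{Osi} D. Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} 368 (2016).
\bibitem{SZ} A. Sisto, A. Zalloum, Morse subsets of injective spaces are strongly contracting, arXiv:2208.13859.
\bibitem{Wei} A. Weil, On algebraic groups of transformations, \emph{Amer. J. Math.} 77 (1955).
\bibitem{Zik} S. Zikas, Rigid birational involutions of $\bbP^3$ and cubic threefolds, \emph{J. \'Ec. polytech. Math.} 10 (2023).
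\end{thebibliography}

\end{document}
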